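\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{microtype}
\usepackage{tcolorbox}
\usepackage{enumitem}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\DP}{\textsc{DP}}
\DeclareMathOperator{\util}{util}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{invariant}{Invariant}

\newtcolorbox{algbox}[1]{title={#1}}
\newcommand{\myparagraph}[1]{\medskip\noindent{\textbf{#1}} }

\title{Decremental, Incremental and Sliding-Window\\ Approximate Maximum Weight Matching in Linear Total Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a $(1-\eps)$-approximate maximum weight matching (MWM) of a general graph can be maintained under edge deletions, or under edge insertions, in total time $m\cdot\poly(1/\eps)$, where $m$ counts the initial and the inserted edges. For deletions, an amortized update time independent of the size of the graph was not known even for unweighted bipartite graphs. For insertions, update time $\poly(1/\eps)$ was known only for bipartite graphs.

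We also obtain constant amortized update time, $2^{\poly(1/\eps)}$, for two kinds of sequences that mix insertions with deletions: sliding windows, where edges leave in the order in which they arrived, and sequences in which only initial edges are deleted. The best previous bounds for these were the polynomial ones for unrestricted updates. The algorithm for insertions is deterministic. The others are always correct, and their time bounds hold in expectation against an adaptive adversary. All of them are built on an auction in which prices can fall as well as rise.
\end{abstract}

\section{Introduction}

Consider a simple graph $G=(V,E)$ on $n$ vertices, not necessarily bipartite, whose edges have weights $w(e)\in[1,n^{O(1)}]$. For a set $F$ of edges, let $\mu(F)$ be the largest weight $w(M)=\sum_{e\in M}w(e)$ of a matching $M\subseteq F$. A matching $M\subseteq E$ is a \emph{$(1-\eps)$-approximate maximum weight matching} (MWM) if $w(M)\ge(1-\eps)\mu(E)$.

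When the graph does not change, such a matching can be found in linear time. Duan and Pettie~\cite{DP14} need $O(m\eps^{-1}\log\eps^{-1})$ time on $m$ edges, and the multiplicative auction of Zheng and Henzinger~\cite{ZH23} needs $O(m\eps^{-1})$ time on bipartite graphs. The auction has a further property: its \emph{total} time stays linear while vertices are deleted on one side and inserted, with sorted edges, on the other. These are updates under which prices never have to fall.

We ask how far this phenomenon extends. For which update sequences is maintaining an approximate MWM as cheap, up to a function of $\eps$, as computing one? We show that this is so for arbitrary edge deletions, for arbitrary edge insertions, and for sliding windows, in all cases on general weighted graphs.

\subsection{Dynamic matching algorithms}

All update times below are amortized. Under the OMv conjecture, exact matching needs update time $n^{1-o(1)}$ even with only insertions or only deletions~\cite{Dah16}. A polynomial dependence on $1/\eps$ is therefore the best one can expect.

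\myparagraph{Deletions.}
In the \emph{decremental} setting, Bernstein, Probst Gutenberg and Saranurak~\cite{BGS20} obtained update time $\poly(\log n,1/\eps)$ for unweighted bipartite graphs, and the bound was improved in~\cite{JJST22}. General graphs were treated by Assadi, Bernstein and Dudeja~\cite{ABD22}, and weighted general graphs in~\cite{Dud23,CST25,BCDLST25}. The latest bound for weighted general graphs is Chen's total time $O((m\eps^{-8}+n\eps^{-47})\log^{O(1)}n)$~\cite{Che26b}. All of these algorithms lose a polylogarithmic factor.

\myparagraph{Insertions.}
In the \emph{incremental} setting, Grandoni et al.~\cite{GLSSS19} achieved update time $(1/\eps)^{O(1/\eps)}$ for unweighted general graphs. Blikstad and Kiss~\cite{BK23} achieved $\poly(1/\eps)$ for unweighted bipartite graphs, and this extends to weighted bipartite graphs~\cite{BCDLST25}. For general graphs, the first bound polynomial in $1/\eps$ and $\log n$ is Chen's total time $O((m\eps^{-3}+n\eps^{-6})\log^3n)$~\cite{Che26b}.

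\myparagraph{Insertions and deletions.}
For unrestricted (\emph{fully dynamic}) updates and fixed $\eps$, the known update times are $O(\sqrt m)$~\cite{GP13,BCDLST25}, $n/2^{\Omega(\sqrt{\log n})}$~\cite{Liu24}, and bounds in terms of the unknown density of ordered Ruzsa--Szemer\'edi graphs~\cite{BG24,AKK25}. In a \emph{sliding window}, every deletion removes the oldest edge. Matchings in this model have been studied with the aim of saving space, at approximation ratios of $2$ or worse~\cite{CMS13,ADKN23}. For $(1-\eps)$-approximation we know of no update time better than the fully dynamic ones. The general reduction of Peng and Rubinstein~\cite{PR23} from sliding windows to insertions requires a worst-case update time, which the algorithms above do not provide.

\subsection{Linear program for MWM}

By Edmonds' theorem~\cite{Edm65}, $\mu(F)$ is the optimum of the following linear program, in which $S$ ranges over the vertex sets of odd size at least three.
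\begin{equation}\label{eq:lp}
\begin{aligned}
\min\quad&\sum_{v\in V}\pi_v+\sum_S\frac{|S|-1}{2}\,z_S\\
\text{s.t.}\quad&\pi_u+\pi_v+\sum_{S\ni u,v}z_S\ge w(uv)&&\forall uv\in F\\
&\pi,z\ge0
\end{aligned}
\end{equation}
It is well known that, at the cost of a factor $1+\eps$, only sets of size $O(1/\eps)$ are needed (see e.g.~\cite{AG14}). Our algorithms keep a price for each vertex and never handle the variables $z_S$. These appear only in the analysis and inside the algorithm of Duan and Pettie, which we call as a black box.

\subsection{First-order and sampling methods for LPs}

The decremental algorithms above spread a fractional matching over many edges, so that many deletions are needed to damage it. They do so by congestion balancing~\cite{BGS20,ABD22} or by entropy regularization~\cite{JJST22,CST25}, and they recompute it from the whole graph a polylogarithmic number of times. We also spread our solution, but at each value of the optimum we can afford to read the graph only $\poly(1/\eps)$ times. To achieve this we adapt Clarkson's recursive sampling algorithm for linear programming~\cite{Cla95}. Assadi~\cite{Ass24} has used the related method of sampling and reweighting to compute matchings in streams.

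\subsection{Auction algorithms}

In an auction algorithm~\cite{Ber81,DGS86,ZH23}, a pair with positive utility makes a bid, which raises a price. The running time is bounded by the fact that prices only rise. We give up this monotonicity and use the Euclidean potential of online gradient descent~\cite{Zin03} in its place.

The closest earlier methods are the following. Blikstad and Kiss~\cite{BK23} raise the loads of both endpoints of an underloaded edge, in bipartite graphs. Chen~\cite{Che26b} regularizes only the vertex duals and leaves the odd sets to a static algorithm on a sparse subgraph, which he obtains from a cut partition. We divide the work in the same way, but need no such partition. Terao~\cite{Ter26} gives a price-based streaming algorithm for general graphs.

\subsection{Our contribution}

Our auction has two rules.
\begin{center}
\textit{An edge with large utility raises the prices of both its endpoints.\\
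If the prices are too high, every vertex missed by a best matching at these prices is marked down.}
\end{center}
After $\poly(1/\eps)$ rounds, either the prices bound the optimum from above, or the bids and the matchings together contain a heavy matching. In the second case they still do so after many deletions, provided that the bids were small.

In the theorems, $m$ is the number of initial edges plus the number of insertions, and the matching is maintained explicitly. A \emph{Las Vegas} algorithm is correct after every update. Its time bound holds in expectation, even if the adversary sees all random choices made so far.

\begin{restatable}{theorem}{thmdec}\label{thm:dec}
For every $0<\eps<1$, a Las Vegas algorithm maintains a $(1-\eps)$-approximate MWM of a general graph under edge deletions in total time $m\cdot\poly(1/\eps)$.
\end{restatable}

\begin{restatable}{theorem}{thminc}\label{thm:inc}
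For every $0<\eps<1$, a deterministic algorithm maintains a $(1-\eps)$-approximate MWM of a general graph under edge insertions in total time $m\cdot\poly(1/\eps)$.
\end{restatable}

Under the OMv conjecture, both bounds are optimal up to the degree of the polynomial. That degree is large, and we have not tried to reduce it.

Call a sequence of insertions and deletions \emph{one-way} if it deletes only initial edges. A deleted edge may be inserted again, and then counts as a new edge. Along a one-way sequence the optimum can move both up and down. We prove that it can cross the gap between $\theta$ and $(1+\eps)\theta$ only a bounded number of times, once the weights are bounded. The proof uses Hilbert's inequality. A stronger form of this statement lets us combine the two algorithms above.

\begin{restatable}{theorem}{thmmix}\label{thm:mix}
For every $0<\eps<1$, a Las Vegas algorithm maintains a $(1-\eps)$-approximate MWM of a general graph in total time $m\cdot2^{\poly(1/\eps)}$ under any sequence of edge insertions and deletions of either of the following kinds:
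\begin{enumerate}[nosep]
\item[(1)] one-way sequences;
\item[(2)] sequences in which every deletion removes the oldest edge of the graph.
\end{enumerate}
\end{restatable}

In (2), the size of the window may vary arbitrarily and need not be known. We make no claim about unrestricted updates, which remain open.

\section{The auction}

\myparagraph{Preprocessing of the weights.}
We use the weight reduction of Bernstein, Chen, Dudeja, Langley, Sidford and Tu. It passes each update unchanged to a few instances with a small range of weights and combines their outputs. We state it in this form.

\begin{lemma}[{\cite[Theorem 5.9]{BCDLST25}}; see also {\cite[Section 4]{Che26a}}]\label{lem:weights}
There are a constant $c>0$ and fixed weight intervals, each of ratio $O(\eps^{-5})$ and with every weight lying in $O(1)$ of them, such that the following holds. Suppose that a $(1-c\eps)$-approximate MWM is maintained on the edges of each interval. Then a $(1-\eps)$-approximate MWM of the whole graph can be maintained deterministically, with $\poly(1/\eps)$ additional time per initial edge, per update, and per change to one of these matchings.
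\end{lemma}

Restricting to a weight interval preserves each kind of update sequence that we consider, and an algorithm cannot change its matching more often than its running time allows. So from now on all weights lie in $[1,W]$, where $W=O(\eps^{-5})$. For unweighted graphs $W=1$ and the lemma is not needed.

We fix $\gamma=\Theta(\eps)$ such that $1/\gamma$ is an integer and $\gamma\le\min\{1/100,c\eps/12\}$. It suffices to maintain a $(1-12\gamma)$-approximate MWM.

\myparagraph{Notation.}
The symbol $O^*(\cdot)$ hides factors polynomial in $W/\gamma$. By $\DP(F)$ we denote the deterministic algorithm of~\cite{DP14}. It finds a $(1-\gamma)$-approximate MWM of $F$ in time $O^*(|F|+1)$, for any edge weights; edges of nonpositive weight are discarded first. Our edge sets may contain two parallel edges between a pair of vertices, but not more.

Arithmetic on weights and prices, and drawing a uniformly random index, take constant time. A deleted edge is given by a pointer. Arrays indexed by $V$ are initialized lazily, so our bounds have no term depending on $n$.

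For \emph{prices} $y\in\R^V_{\ge0}$ and an edge $e=uv$, let $y(e)=y_u+y_v$ and $\util_y(e)=w(e)-y(e)$. We extend functions on edges or vertices to sets by summation, and write $V(M)$ for the vertices matched by $M$. An edge is \emph{profitable} if $\util_y(e)>\gamma$. For a matching $M$ and an edge set $F$, define
\[
\val_y(M)=\|y\|_1+\sum_{e\in M}\bigl(\util_y(e)-2\gamma\bigr),
\qquad
L_F(y)=\max_{\text{matchings }M\subseteq F}\val_y(M).
\]
Since $\val_y(M)\ge w(M)-2\gamma|M|$ and all weights are at least $1$, any prices give an upper bound on the optimum:
\begin{equation}\label{eq:weak}
(1-2\gamma)\,\mu(F)\le L_F(y).
\end{equation}

\myparagraph{Algorithm.}
Set
\[
\lambda=\gamma/3,\qquad T=\lceil12W/\gamma^2\rceil,\qquad\text{so that}\qquad\lambda T\ge4W/\gamma .
\]
An \emph{auction} on an edge set $F$ with \emph{threshold} $\theta$ starts from $y=0$ and $x=0$. It performs the following two operations, with $e\in F$, $\eta>0$ and $H\subseteq F$.

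\begin{algbox}{\textsc{Bid}$(e=uv,\eta)$}
Increase each of $y_u$, $y_v$ and $x_e$ by $\eta$.
\end{algbox}

\begin{algbox}{\textsc{Test}$(H)$}
\begin{enumerate}[nosep]
\item $M\leftarrow\DP(H)$, run with the weights $\util_y(e)-2\gamma$.
\item If $\val_y(M)<\theta$, the test \emph{passes} and nothing changes.
\item Otherwise perform a \emph{markdown} with $M$: set $y_v\leftarrow\max\{0,y_v-\lambda\}$ for all $v\notin V(M)$.
\end{enumerate}
\end{algbox}

The operations may come in any order, and $F$ may grow in the meantime, subject to three conditions.
\begin{enumerate}[label=(A\arabic*),nosep]
\item\label{A1} $\theta\ge1/2$, and no matching in $F$ has more than $4\theta$ edges.
\item\label{A2} An edge bids only while it is profitable, and $x_e\le\lambda$ at all times.
\item\label{A3} The auction ends no later than its $T$-th markdown.
\end{enumerate}
We write $M_1,M_2,\dots$ for the matchings of the markdowns. An auction that reaches $T$ markdowns is \emph{complete}.

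We keep a list of the nonzero prices, so a test takes time $O^*(|H|+|\operatorname{supp}y|+1)$. The matching in a test has $\val_y(M)\ge(1-\gamma)L_H(y)$. Hence
\begin{equation}\label{eq:pass}
\text{if \textsc{Test}$(H)$ passes, then }L_H(y)\le\theta/(1-\gamma).
\end{equation}

\myparagraph{Invariants maintained by the algorithm.}
Every auction has the following two properties.

\begin{invariant}\label{inv:bids}
$\|x\|_1\le16\lambda T\theta$.
\end{invariant}
\begin{proof}
An edge that bids has $y(e)<W-\gamma$, and its bid is at most $\lambda<\gamma$. So no price ever exceeds $W$. Markdowns lower a price by at most $\lambda T$ in total. Thus the bids of the edges at any one vertex sum to at most $W+\lambda T\le2\lambda T$. By \ref{A1}, the endpoints of a maximal matching are at most $8\theta$ vertices, and they cover $F$.
\end{proof}

\begin{invariant}\label{inv:regret}
After $t$ markdowns, every $p\in\R^V_{\ge0}$ satisfies
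\[
\lambda t\theta\le\tfrac12\|p\|_2^2+\sum_ex_e\util_p(e)+\lambda\sum_{i=1}^t\bigl(\|p\|_1+\util_p(M_i)\bigr).
\]
\end{invariant}
\begin{proof}
Let $\Phi=\frac12\|y-p\|_2^2$. By \ref{A2}, a bid of $\eta$ by $e$ changes $\Phi$ by
\[
\eta\bigl(y(e)-p(e)\bigr)+\eta^2=\eta\bigl(\util_p(e)-\util_y(e)+\eta\bigr)\le\eta\bigl(\util_p(e)-\gamma+\lambda\bigr).
\]
Now consider a markdown with $M$ that changes $y$ to $y'$. Let $U=V\setminus V(M)$ and $\delta_v=y_v-y'_v$. A vertex $v\in U$ changes $\Phi$ by
\[
\delta_v(p_v-y'_v)-\delta_v^2/2\le\lambda(p_v-y'_v)=\lambda(p_v-y_v+\delta_v),
\]
because either $\delta_v=\lambda$, or $y'_v=0$ and $\delta_v\le\lambda$. We have $p(U)+w(M)=\|p\|_1+\util_p(M)$, and in the same way $y(U)+w(M)=\|y\|_1+\util_y(M)\ge\val_y(M)\ge\theta$. So the markdown changes $\Phi$ by at most
\[
\lambda\bigl(\|p\|_1+\util_p(M)-\theta\bigr)+\lambda\sum_v\delta_v .
\]
Markdowns can remove only what bids have added, so the $\delta_v$ of all markdowns sum to at most $2\|x\|_1$. Add up all the changes. The multiples of $\|x\|_1$ cancel because $\gamma=3\lambda$. The claim follows since $\Phi$ starts at $\frac12\|p\|_2^2$ and is never negative.
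\end{proof}

\myparagraph{Approximation factor.}
We will apply Invariant~\ref{inv:regret} to a nearly optimal dual solution. The next lemma is the usual removal of large odd sets. What matters to us is that the remaining odd sets contribute little to all edges together.

\begin{lemma}\label{lem:dual}
For every edge set $H$ there are $p\in[0,W]^V$ and $r\in[0,W]^H$ such that
\begin{enumerate}[label=(\roman*),nosep]
\item $p(e)+r_e\ge w(e)$ for every $e\in H$;
\item $\|p\|_1+r(M)\le(1+\gamma)\mu(H)$ for every matching $M\subseteq H$;
\item $\|r\|_1\le2\mu(H)/\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(\pi,z)$ be optimal in \eqref{eq:lp} for $H$. Call $S$ \emph{small} if $|S|\le1/\gamma$, and \emph{large} otherwise. Set
\[
p_v=\min\Bigl\{W,\ \pi_v+\tfrac12\sum_{\text{large }S\ni v}z_S\Bigr\},
\qquad
r_{uv}=\min\Bigl\{W,\sum_{\text{small }S\ni u,v}z_S\Bigr\}.
\]
Then (i) follows from the feasibility of $(\pi,z)$ and from $w(e)\le W$. For (ii), a large set has $|S|/2\le(1+\gamma)(|S|-1)/2$, and a small set contains at most $(|S|-1)/2$ edges of $M$. For (iii), a small set contains at most $|S|(|S|-1)\le\frac2\gamma\cdot\frac{|S|-1}2$ edges of $H$.
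\end{proof}

We always extend $r$ by zero outside $H$. In a complete auction, define the \emph{mass} of an edge as
\[
a_e=x_e+\lambda\cdot|\{t:e\in M_t\}|.
\]
We show that $O^*(\theta)$ random edges from the auction contain a heavy matching, even after edges of total mass $\theta$ have been removed. The sampling step is Maurey's empirical method~\cite{Pis81}. It needs no union bound, and therefore costs no logarithm.

\begin{lemma}\label{lem:round}
Consider a complete auction and an edge set $D$ with $a(D)\le\theta$. Draw $q=\lceil9T^2\theta\rceil$ edges independently, each equal to $e$ with probability $x_e/\|x\|_1$ (draw none if $x=0$). Let $H$ consist of the drawn edges and the edges of $M_1,\dots,M_T$, except those in $D$. Then $\mu(H)\ge(1-2\gamma)\theta$ with probability at least $1/2$.

In particular, if an auction on $F$ is complete, then $\mu(F)\ge(1-2\gamma)\theta$.
\end{lemma}
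\begin{proof}
Write $\chi$ for indicator vectors. For $e=uv\notin D$ let $\phi(e)=(w(e)/W,\ \chi_{\{u,v\}},\ \chi_{\{e\}})\in\R\times\R^V\times\R^F$, and for $e\in D$ let $\phi(e)=0$. Then $\|\phi(e)\|_2^2\le4$. Let $X=\|x\|_1$, let $e_1,\dots,e_q$ be the drawn edges, and put
\[
\Delta=\sum_ex_e\phi(e)-\frac Xq\sum_{i=1}^q\phi(e_i),
\]
with $\Delta=0$ if $x=0$. This is a sum of $q$ independent vectors of mean zero, so $\mathbb E\|\Delta\|_2^2\le4X^2/q$. Invariant~\ref{inv:bids} gives $X\le6\gamma T\theta$. By Markov's inequality, with probability at least $1/2$,
\begin{equation}\label{eq:delta}
\|\Delta\|_2^2\le8X^2/q\le32\gamma^2\theta .
\end{equation}

Suppose that \eqref{eq:delta} holds and yet $\mu(H)<(1-2\gamma)\theta$. Take $p,r$ from Lemma~\ref{lem:dual} for $H$. By (i) and (ii),
\begin{equation}\label{eq:mt}
\|p\|_1+\util_p(M_t\setminus D)\le(1-\gamma)\theta\qquad\text{for all }t.
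\end{equation}
By (ii) and (iii), $\|p\|_2^2\le W\theta$ and $\|r\|_2^2\le2W\theta/\gamma$. As $\theta\ge1/2$, the vector $\psi=(W,-p,-r)$ has $\|\psi\|_2^2\le3W^2\theta/\gamma$.

For $e\notin D$ we have $\langle\phi(e),\psi\rangle=\util_p(e)-r_e$. By (i), $\langle\phi(e_i),\psi\rangle\le0$ for every drawn edge. Therefore
\[
\sum_{e\notin D}x_e\bigl(\util_p(e)-r_e\bigr)\le\langle\Delta,\psi\rangle\le\sqrt{96\gamma}\,W\theta\le W\theta .
\]
Also $\sum_ex_er_e\le\lambda\|r\|_1\le\theta$, by \ref{A2} and (iii). Hence $\sum_{e\notin D}x_e\util_p(e)\le2W\theta$.

Now apply Invariant~\ref{inv:regret} with $t=T$. The edges of $D$ contribute at most $W\cdot a(D)\le W\theta$ to its right-hand side. With \eqref{eq:mt} we get
\[
\lambda T\theta\le\tfrac12W\theta+2W\theta+W\theta+\lambda T(1-\gamma)\theta .
\]
This says $\lambda T\le3.5W/\gamma$, which contradicts the choice of $T$.
\end{proof}

\section{Partially dynamic algorithms}

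\subsection{Trimming the graph}

An auction works at a single threshold, and the optimum may pass through $\Theta(\log n)$ scales. We cannot read the whole graph at each of them. The following lemma selects the edges that matter at a given scale. Here $E$ denotes the current edge set.

\begin{lemma}\label{lem:trim}
Along a one-way sequence, with $O(m)$ total bookkeeping, one can support an operation $\textsc{Trim}(\theta)$ that returns a set $F\subseteq E$ with $\mu(E\setminus F)\le\gamma\theta$ in time $O(|F|+1)$.

Suppose that every call has $1/2\le\theta\le Wm$ and $\mu(E)\le8W\theta$, and that at most $h$ calls have $\theta$ in any one dyadic interval $[2^b,2^{b+1})$. Then the sum of $|F|+\theta$ over all calls is $O^*(hm)$.
\end{lemma}
\begin{proof}
We give every edge a label. In a copy of the initial graph, repeatedly remove a vertex of maximum degree, and give label $i$ to the edges that disappear in step $i$. This takes linear time with a bucket queue. If $d_i$ initial edges have label $i$, then $d_1\ge d_2\ge\cdots$, and the initial edges with labels above $i$ form a graph of maximum degree $d_{i+1}$. For the inserted edges, maintain a greedy maximal matching of these edges alone. Label each of them with the size of this matching just after its insertion.

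Keep the surviving initial edges and the inserted edges in two doubly linked lists, sorted by label. Let $\beta=\gamma/(3W)$. The call $\textsc{Trim}(\theta)$ reads both lists from the end and returns the edges with labels above $i=\lfloor\beta\theta\rfloor$. The other initial edges are covered by $i$ vertices, and the other inserted edges by $2i$ vertices. So $\mu(E\setminus F)\le3iW\le\gamma\theta$.

It remains to bound the sum. The values $\theta$ add up to at most $4hWm$. Inserted edges are never deleted, so at the time of a call their labels are at most $\mu(E)\le8W\theta$. An inserted edge with label $\ell$ is thus returned only if $\ell/(8W)\le\theta<\ell/\beta$, which holds for $O^*(h)$ calls.

For the initial edges, let $f(u)=d_{\lfloor u\rfloor+1}$. This function is nonincreasing, and $\int_0^\infty f\le m$. Since $E$ has a vertex cover of size at most $2\mu(E)\le16W\theta$, a call returns at most $16W\theta f(\beta\theta)$ initial edges. For $\theta\in[2^b,2^{b+1})$ we have
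\[
\theta f(\beta\theta)\le2^{b+1}f(\beta2^b)\le\frac4\beta\int_{\beta2^{b-1}}^{\beta2^b}f(u)\,du .
\]
The ranges of integration are disjoint for different $b$. So all calls together return at most $64Whm/\beta$ initial edges.
\end{proof}

We have $\mu(E)\le\mu(F)+\gamma\theta$ after the call, and this stays true when later updates are applied to both $E$ and $F$.

\subsection{Insertions}

\myparagraph{Algorithm.}
The algorithm runs in phases. Each phase receives an estimate $\theta_0$ such that, at its start,
\begin{equation}\label{eq:estimate}
1\le\theta_0\le\mu(E)\le8W\theta_0 .
\end{equation}
The first phase starts as soon as $E\ne\emptyset$, with $\theta_0=w(\DP(E))$.

\begin{algbox}{\textsc{InsertionPhase}$(\theta_0)$}
\begin{enumerate}[nosep]
\item $F\leftarrow\textsc{Trim}(\theta_0)$ and $M\leftarrow\DP(F)$. The output during this phase is $M$.
\item Start an auction on $F$ with threshold $\theta=(1+6\gamma)w(M)$. Set $H\leftarrow\emptyset$.
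\item Until the auction is complete:
\begin{enumerate}[nosep]
\item Examine each edge of $F\setminus H$ that is new or has not been examined since the last markdown. If it is profitable, let it bid $\lambda$ and add it to $H$.
\item Run $\textsc{Test}(H)$. If it passes, wait for $\lceil\gamma\theta/W\rceil$ insertions and add them to $F$.
\end{enumerate}
\item Start the next phase with the estimate $w(M)$.
\end{enumerate}
\end{algbox}

\myparagraph{Approximation factor.}
Let $\mu_0$ be the value of $\mu(E)$ at the start of the phase. By \eqref{eq:estimate}, $\mu(F)\ge(1-\gamma)\mu_0$. So $w(M)\ge(1-\gamma)^2\mu_0$, and $\theta_0\le\mu_0\le\theta$.

Prices only rise between markdowns, so no edge of $F\setminus H$ is profitable after step 3(a). Hence $L_F(y)=L_H(y)$. If the test passes, \eqref{eq:weak} and \eqref{eq:pass} give $\mu(F)\le(1+4\gamma)\theta$. As long as we are waiting, at most $\gamma\theta/W$ edges have arrived since the test. So $\mu(F)\le(1+5\gamma)\theta$ and
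\[
\mu(E)\le(1+6\gamma)\theta=(1+6\gamma)^2w(M).
\]
Thus $M$ is $(1-12\gamma)$-approximate.

The wait ends with one more insertion. At that point a matching in $F$ has at most $(1+5\gamma)\theta+1\le4\theta$ edges, which gives \ref{A1}. Also $1\le w(M)\le\mu(E)\le2w(M)+W$, so the next phase satisfies \eqref{eq:estimate}. Condition \ref{A2} holds because no edge bids twice.

\myparagraph{Running time.}
An edge of $F$ is examined at most $T$ times in a phase. By Invariant~\ref{inv:bids}, $|H|\le16T\theta$, and only endpoints of edges in $H$ have nonzero prices. So a test takes time $O^*(\theta)$. Apart from at most $T+1$ tests, every test follows a wait for at least $\gamma\theta/W$ insertions. A phase therefore takes time $O^*(|F|+\theta)$, for the set $F$ of step 1, plus $O^*(1)$ per insertion. Here $\theta=O(W\theta_0)$.

When a phase ends, Lemma~\ref{lem:round} gives
\[
\mu(E)\ge(1-2\gamma)\theta\ge(1-2\gamma)(1+6\gamma)(1-\gamma)^2\mu_0\ge(1+\gamma)\mu_0 .
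\]
By \eqref{eq:estimate}, only $O^*(1)$ phases have $\theta_0$ in any one dyadic interval. Lemma~\ref{lem:trim} now bounds the total time by $O^*(m)$. With Lemma~\ref{lem:weights} we have proved the following.

\thminc*

\subsection{Deletions}

The main work is to handle a single threshold.

\begin{lemma}\label{lem:threshold}
Let $\theta\ge1/2$, and let $F$ be an edge set with $\mu(F)\le2\theta$ that undergoes deletions. There is a Las Vegas algorithm that maintains a matching in $F$ of weight at least $(1-4\gamma)\theta$ until it stops. When it stops, $\mu(F)\le(1+5\gamma)\theta$. Its total time is $O^*(m_0+\theta)$, where $m_0$ is the initial size of $F$.
\end{lemma}

By Lemma~\ref{lem:round}, a complete auction with small bids survives many deletions. We want these deletions to pay for the auction, so we can invite only a random sample of the edges to bid. The sample may miss a few edges that every heavy matching needs. Then a test passes, and such edges have large utility at the final prices. We collect them in a smaller set, which is sampled at a higher rate and bids in larger steps, and we repeat this idea recursively. The sets shrink so fast that we can afford to rebuild the small ones very often, while $F$ itself is scanned only $O^*(1)$ times.

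\myparagraph{Parameters.}
Let $k=32T$, so that $k\ge2^{21}$ and $k\ge8W/\gamma$. For $j\ge0$ define
\[
k_j=2^jk,\qquad N_j=k_0k_1\cdots k_{j-1},\qquad m_j=m_0/N_j^3,
\]
with $N_0=1$. Let $J$ be the least index with $m_J\le k_J^7\theta$. For $j<J$ define
\[
\eta_j=\lambda\frac{N_j}{N_J},\qquad b_j=\frac{k\theta}2\cdot\frac{N_J}{N_j},\qquad s_j=\lceil4k_j^5b_j\rceil .
\]
If $J\ge1$, then $m_{J-1}>k_{J-1}^7\theta$, which has two consequences. First, $m_J\ge k_{J-1}^4\theta$, and so
\begin{equation}\label{eq:top}
k^4\theta N_J^3\le m_0 .
\end{equation}
Second, for all $j<J$,
\begin{equation}\label{eq:bj}
m_j\ge m_{J-1}\frac{N_{J-1}}{N_j}\ge k_{J-1}^6\theta\frac{N_J}{N_j}\ge2k_j^5b_j .
\end{equation}

\myparagraph{Algorithm.}
We keep nested \emph{tiers} $F=F_0\supseteq F_1\supseteq\dots\supseteq F_J$ with $|F_j|\le m_j$, and an output matching $M$, which is initially empty. Each tier is stored in an array, so that an edge can be added, removed or drawn at random in constant time.

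To \emph{sweep} a nonempty tier $F_j$ with $j<J$, do the following $s_j$ times. Draw a uniformly random $e\in F_j$. If $e$ is profitable and has not yet bid in a sweep of $F_j$ during the current auction, call $\textsc{Bid}(e,\eta_j)$. Sweeping an empty tier does nothing.

The algorithm is the single call $\textsc{Prices}(0)$, and it stops when this call returns. All deletions are received inside \textsc{Serve}, while the recursion is suspended. If the algorithm aborts, we start a new \emph{attempt} from scratch on the current set $F$.

\begin{algbox}{\textsc{Prices}$(j)$}
If $j<J$:
\begin{enumerate}[nosep]
\item $F_{j+1}\leftarrow\emptyset$.
\item For $i=1,\dots,k_j$:
\begin{enumerate}[nosep]
\item $y^i\leftarrow\textsc{Prices}(j+1)$.
\item Add to $F_{j+1}$ every $e\in F_j\setminus F_{j+1}$ with $\util_{y^i}(e)>2\gamma$.
\item If $|F_{j+1}|>m_{j+1}$, abort.
\end{enumerate}
\item Return $(y^1+\dots+y^{k_j})/k_j$.
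\end{enumerate}
If $j=J$, repeat the following:
\begin{enumerate}[nosep,start=4]
\item Start a new auction on $F$ with threshold $\theta$. Do $T$ times:
\begin{enumerate}[nosep]
\item Sweep $F_0,\dots,F_{J-1}$.
\item Run $\textsc{Test}(F_J)$. If it passes, return the prices $y$.
\end{enumerate}
\item The auction is now complete. Call \textsc{Serve}.
\end{enumerate}
\end{algbox}

\begin{algbox}{\textsc{Serve}}
$D\leftarrow\emptyset$. While $a(D)\le\theta$:
\begin{enumerate}[nosep]
\item If $w(M)<(1-4\gamma)\theta$, draw $H$ as in Lemma~\ref{lem:round} and set $M\leftarrow\DP(H)$. Repeat this until $w(M)\ge(1-3\gamma)\theta$.
\item Wait for the next deletion from $F$. Remove the edge from $M$ and from all tiers, and add it to $D$.
\end{enumerate}
\end{algbox}

Condition \ref{A1} holds by assumption. Condition \ref{A2} holds because $x_e\le\sum_{j<J}\eta_j\le\lambda$. An attempt makes at most $N_j$ calls to $\textsc{Prices}(j)$, and $F_j$ gains no edges during such a call.

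\myparagraph{Approximation factor.}
Whenever the algorithm waits for a deletion, $w(M)\ge(1-4\gamma)\theta$. The next invariant shows that it does not stop too early, whatever the random choices are.

\begin{invariant}\label{inv:prices}
When $\textsc{Prices}(j)$ returns $y$, we have $\displaystyle L_{F_j}(y)\le\frac\theta{1-\gamma}+\sum_{l=j}^{J-1}\frac{4W\theta}{k_l}$.
\end{invariant}
\begin{proof}
Denote the right-hand side by $B_j$. For $j=J$ the claim is \eqref{eq:pass}. Let $j<J$, and let $A$ be a matching in $F_j$ at the time of the return. Then $A\subseteq F_j$ throughout the call. Let $A_i=A\cap F_{j+1}$ at the moment when $y^i$ is returned. By induction, $\val_{y^i}(A_i)\le B_{j+1}$, so
\[
\val_{y^i}(A)\le B_{j+1}+\sum_{e\in A\setminus A_i}\bigl(\util_{y^i}(e)-2\gamma\bigr).
\]
If a term of this sum is positive, its edge enters $F_{j+1}$ in step 2(b) and stays there for the rest of the call. So each edge of $A$ has a positive term for at most one $i$, and that term is at most $W$. As $\val_y(A)$ is affine in $y$ on nonnegative vectors, averaging over $i$ gives $\val_y(A)\le B_{j+1}+W|A|/k_j\le B_j$.
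\end{proof}

For $j=0$ the sum in the invariant is at most $8W\theta/k\le\gamma\theta$. By \eqref{eq:weak}, $\mu(F)\le(1+5\gamma)\theta$ when the algorithm stops.

\myparagraph{Probability of aborting.}
Call a sweep of $F_j$ \emph{bad} if more than $m_j/k_j^5$ edges of $F_j$ are profitable at its end.

\begin{lemma}\label{lem:abort}
An attempt aborts with probability at most $1/2$.
\end{lemma}
\begin{proof}
We may assume $J\ge1$. We first show that an attempt without bad sweeps does not abort. Prices only rise between a sweep and the next test. So whenever $\textsc{Prices}(J)$ returns a vector, at most $m_j/k_j^5$ edges of $F_j$ are profitable at that vector, for each $j<J$.

A vector $y^i$ in $\textsc{Prices}(j)$ is an average of such vectors, and $F_j$ has only lost edges since they were returned. Utilities are at most $W$. Hence an edge with $\util_{y^i}(e)>2\gamma$ is profitable at more than a $\gamma/W$ fraction of the averaged vectors. So step 2(b) adds at most $(W/\gamma)m_j/k_j^5\le m_j/k_j^4$ edges. Its $k_j$ executions add at most $m_j/k_j^3=m_{j+1}$ edges, as required.

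Next fix a sweep of $F_j$, and condition on everything that happened before it. By Invariant~\ref{inv:bids}, the sweeps of $F_j$ in one auction make at most $16\lambda T\theta/\eta_j=b_j$ bids. Call an edge of $F_j$ \emph{eligible} if it would bid on being drawn. The set of eligible edges only shrinks during the sweep. If the sweep is bad, then by \eqref{eq:bj} at least $m_j/(2k_j^5)$ edges are eligible at its end, and hence throughout.

Call a draw a \emph{success} if it causes a bid, or if fewer than $m_j/(2k_j^5)$ edges are eligible when it is made. Since $|F_j|\le m_j$, each draw is a success with conditional probability at least $1/(2k_j^5)$. So the number of successes dominates a binomial variable of mean at least $2b_j$. A bad sweep has at most $b_j$ successes. By the Chernoff bound, the sweep is bad with probability at most $e^{-b_j/4}$.

Finally we take a union bound. We have $m_0=m_JN_J^3\le\theta k_J^{3J+7}$ and $1\le J\le\log_2k_J$. Using $k_J\ge2^{21}$ and $\theta\ge1/2$,
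\[
\ln m_0\le\ln\theta+10(\log_2k_J)^2\le\theta k_J .
\]
Also $b_j\ge k\theta k_{J-1}/2=k\theta k_J/4$, and therefore $e^{-b_j/4}\le m_0^{-k/16}$. At most $N_J$ auctions end with a passed test, and every complete auction but the last is followed by a deletion. By \eqref{eq:top}, each of $N_J$, $J$ and $T$ is at most $m_0$. So an attempt has at most $3m_0$ auctions and at most $3m_0^3$ sweeps. The lemma follows from $3m_0^{3-k/16}\le1/2$.
\end{proof}

\myparagraph{Running time.}
The expected number of attempts is at most $2$. It suffices to show that an attempt takes expected time $O^*(m_0+\theta)$, conditioned on the past. We use that $N_j\ge k^j$, and that $\theta N_J^3\le m_0+\theta$, which is \eqref{eq:top} for $J\ge1$ and trivial for $J=0$.

\emph{One auction.} We have
\[
\sum_{j<J}s_j=O\Bigl(k^6\theta N_J\sum_j\frac{32^j}{N_j}\Bigr)=O^*(\theta N_J),
\qquad
m_J\le k^72^{7J}\theta\le k^7\theta N_J .
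\]
So an auction creates $O^*(\theta N_J)$ nonzero prices and takes time $O^*(\theta N_J)$. Within this time we also build an array that lists each bid of size $\eta_j$ exactly $N_j$ times. Its length is $\|x\|_1N_J/\lambda\le16T\theta N_J$, and it lets us draw an edge for Lemma~\ref{lem:round} in constant time.

\emph{Complete auctions.} Consider an edge whose highest tier is $F_j$. If $j<J$, its mass is at most $\eta_0+\dots+\eta_j\le2\eta_j$. If $j=J$, its mass is at most $\lambda+\lambda T\le k$. In both cases $a_e\le kN_j/N_J$. At most $m_j$ edges are deleted from $F_j$ during each of the at most $N_j$ calls to $\textsc{Prices}(j)$. So the mass deleted during the whole attempt is at most
\[
\sum_{j\le J}N_jm_j\cdot\frac{kN_j}{N_J}=\frac{km_0}{N_J}\sum_{j\le J}\frac1{N_j}\le\frac{2km_0}{N_J}.
\]
Every complete auction but the last loses mass more than $\theta$. There are thus at most $1+2km_0/(\theta N_J)$ complete auctions, and they take time $O^*(\theta N_J+m_0)$ in total.

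\emph{The other auctions and the averages.} At most $N_J$ auctions end with a passed test. We store a price vector as a list of nonzero entries. The list returned by one auction is processed by $J\le N_J$ enclosing calls. All of this takes time $O^*(\theta N_J^3)$.

\emph{The tiers.} The scans in step 2(b) take time $O(\sum_{j<J}N_{j+1}m_j)=O(m_0\sum_jk_j/N_j^2)=O(km_0)$. This also pays for removing edges from the tiers.

\emph{The output.} One trial in step 1 of \textsc{Serve} takes time $O^*(\theta)$, since $|H|\le q+4T\theta$. It uses fresh random choices while $D$ is fixed. By Lemma~\ref{lem:round}, with probability at least $1/2$ it gives $w(M)\ge(1-\gamma)(1-2\gamma)\theta\ge(1-3\gamma)\theta$. After a successful trial, more than $\gamma\theta/W$ deletions occur before the next trial. So all trials take expected time $O^*(m_0+\theta)$.

This completes the proof of Lemma~\ref{lem:threshold}.

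\myparagraph{Lowering the threshold.}
Start with $\theta=w(\DP(E))$. While $E\ne\emptyset$, run the algorithm of Lemma~\ref{lem:threshold} on $F=\textsc{Trim}(\theta)$, and divide $\theta$ by $1+\gamma$ when it stops. At that moment $\mu(E)\le(1+6\gamma)\theta$ for the old value of $\theta$. So $\mu(E)\le(1+8\gamma)\theta$ holds at all times. In particular $\theta\ge1/2$ while $E\ne\emptyset$, and the output has weight at least $\frac{1-4\gamma}{1+8\gamma}\mu(E)\ge(1-12\gamma)\mu(E)$.

A dyadic interval contains $O(1/\gamma)$ of the thresholds. By Lemmas~\ref{lem:trim} and~\ref{lem:threshold}, the expected total time is $O^*(m)$. With Lemma~\ref{lem:weights} we have proved the following.

\thmdec*

\section{Mixing insertions and deletions}

Fix a one-way sequence, and let $E_t$ be the edge set after $t$ updates. For a time interval $I=[s,t]$, let $E^\cap_I$ be the set of edges present at all times in $I$, and $E^\cup_I$ the set of edges present at some time in $I$. As $t$ grows, $E^\cap_I$ undergoes only deletions and $E^\cup_I$ only insertions, and $E^\cap_I\subseteq E_t\subseteq E^\cup_I$. While the two sets have nearly the same optimum, a good matching of $E^\cap_I$ is a good matching of $E_t$. When the optima drift apart, we start again. The next lemma shows that this happens rarely.

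\begin{lemma}\label{lem:alternation}
Let $\theta\ge1/2$, and let $I_i=[s_i,t_i]$ for $i=1,\dots,R$ be time intervals of a one-way sequence with $t_i\le s_{i+1}$. Suppose that
\[
\mu(E^\cap_{I_i})\le\theta\qquad\text{and}\qquad\mu(E^\cup_{I_i})\ge(1+2\gamma)\theta\qquad\text{for all }i .
\]
Then $\ln R\le1+10\pi W\gamma^{-3/2}$.
\end{lemma}

The idea is that dual solutions and matchings from the intervals represent the order on $\{1,\dots,R\}$ by inner products with a large margin. Forster, Schmitt and Simon~\cite{FSS01} showed that such a margin is $O(1/\log R)$. The last step of our proof is a short derivation of this bound.

\begin{proof}
Take $p^i,r^i$ from Lemma~\ref{lem:dual} for $E^\cap_{I_i}$, and let $c_i(e)=p^i(e)+r^i_e$ for every edge $e$ of the sequence. Then $c_i(e)\ge w(e)$ on $E^\cap_{I_i}$. Since $r^i$ vanishes elsewhere, \emph{every} matching $M$ has $c_i(M)\le(1+\gamma)\theta$.

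Let $P_l\subseteq E^\cup_{I_l}$ be an inclusion-minimal matching of weight at least $(1+2\gamma)\theta$. It has at most $(1+2\gamma)\theta+1\le4\theta$ edges. Let $A_l$ be the set of inserted edges in $P_l$. There are two cases for $i\ne l$.
\begin{itemize}
\item Let $i>l$. Inserted edges are never deleted, so $A_l\subseteq E^\cap_{I_i}$. Hence $c_i(A_l)\ge w(A_l)$.
\item Let $i<l$. An initial edge that is present during $I_l$ was present at all earlier times, so $P_l\setminus A_l\subseteq E^\cap_{I_i}$. Hence $c_i(A_l)\le(1+\gamma)\theta-w(P_l\setminus A_l)\le w(A_l)-\gamma\theta$.
\end{itemize}
Define the vectors
\[
\alpha_i=\bigl(p^i,\ r^i,\ W\sqrt\theta\bigr),
\qquad
\beta_l=\Bigl(\chi_{V(A_l)},\ \chi_{A_l},\ \frac{\gamma\theta/2-w(A_l)}{W\sqrt\theta}\Bigr).
\]
Then $\langle\alpha_i,\beta_l\rangle=c_i(A_l)-w(A_l)+\gamma\theta/2$. This is at least $\gamma\theta/2$ for $i>l$, and at most $-\gamma\theta/2$ for $i<l$. Consequently
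\begin{equation}\label{eq:hilbertlow}
\sum_{i\ne l}\frac{\langle\alpha_i,\beta_l\rangle}{i-l}\ge\frac{\gamma\theta}2\sum_{i\ne l}\frac1{|i-l|}=\gamma\theta\sum_{d=1}^{R-1}\frac{R-d}d\ge\gamma\theta R(\ln R-1).
\end{equation}

On the other hand, the vectors are short. By Lemma~\ref{lem:dual} and $|A_l|\le4\theta$,
\[
\|\alpha_i\|_2^2\le2W\theta+2W\theta/\gamma+W^2\theta\le3W^2\theta/\gamma,
\qquad
\|\beta_l\|_2^2\le8\theta+4\theta+16\theta=28\theta .
\]
Hilbert's inequality~\cite{HLP52} states that $\bigl|\sum_{i\ne l}u_iv_l/(i-l)\bigr|\le\pi\|u\|_2\|v\|_2$ for all $u,v\in\R^R$. Apply it in each coordinate, and sum over the coordinates using the Cauchy--Schwarz inequality. The left-hand side of \eqref{eq:hilbertlow} is then at most
\[
\pi\Bigl(\sum_i\|\alpha_i\|_2^2\Bigr)^{1/2}\Bigl(\sum_l\|\beta_l\|_2^2\Bigr)^{1/2}\le10\pi RW\theta/\sqrt\gamma .
\]
Comparing the two bounds proves the lemma.
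\end{proof}

\myparagraph{Algorithm for one-way sequences.}
We run the algorithms of the previous section with $\gamma/12$ in place of $\gamma$, so that they maintain $(1-\gamma)$-approximate matchings. A phase starts at a time $s$ with $E_s\ne\emptyset$, and receives an estimate $\theta_0$ that satisfies \eqref{eq:estimate}.

\begin{algbox}{\textsc{MixedPhase}$(\theta_0)$}
\begin{enumerate}[nosep]
\item Let $F^-$ and $F^+$ be two copies of $F=\textsc{Trim}(\theta_0)$.
\item Apply the deletions, and only these, to $F^-$. Maintain a matching $M^-$ of $F^-$ with the decremental algorithm. The output is $M^-$.
\item Apply the insertions, and only these, to $F^+$. Maintain a matching $M^+$ of $F^+$ with the incremental algorithm.
\item End the phase as soon as an update results in $w(M^+)>(1+10\gamma)w(M^-)$.
\end{enumerate}
\end{algbox}

The next phase starts immediately, before the output for that update is reported. If the graph is empty, it starts at the next insertion instead. For $s=0$ we take $\theta_0=w(\DP(E_0))$. For $s>0$ we take $\theta_0=\max\{1,w(M)-W\}$, where $M$ is the output at time $s-1$. This satisfies \eqref{eq:estimate}, because $w(M)-W\le\mu(E_s)\le2w(M)+W$.

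\myparagraph{Approximation factor.}
At the start of a phase, $\theta_0\le\mu(E_s)\le\mu(F)+\gamma\theta_0$. So throughout the phase
\begin{equation}\label{eq:thetazero}
\theta_0\le\mu(F^+)/(1-\gamma).
\end{equation}
The condition in step 4 is false at time $s$. At any time $t$ at which it is false,
\[
\mu(E_t)\le\mu(F^+)+\gamma\theta_0\le\frac{\mu(F^+)}{1-\gamma}\le\frac{1+10\gamma}{(1-\gamma)^2}\,w(M^-).
\]
Thus the output is $(1-12\gamma)$-approximate.

\myparagraph{Running time.}
Suppose that a phase ends at time $t$, and let $I=[s,t]$. We have $F^+\subseteq E^\cup_I$ and $E^\cap_I\subseteq F^-\cup(E_s\setminus F)$. By step 4 and \eqref{eq:thetazero},
\[
\mu(E^\cap_I)\le\frac{w(M^-)}{1-\gamma}+\gamma\theta_0\le\frac1{1-\gamma}\Bigl(\frac1{1+10\gamma}+\gamma\Bigr)\mu(E^\cup_I)\le(1-7\gamma)\,\mu(E^\cup_I).
\]
Assign to the phase the least integer power $\theta$ of $1+\gamma$ that is at least $\max\{\mu(E^\cap_I),\,\mu(E_s)/2\}$. This maximum is at most $\mu(E_s)$, and also at most $(1-7\gamma)\mu(E^\cup_I)$. Therefore
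\[
\tfrac12\le\tfrac12\theta_0\le\theta\le16W\theta_0,
\qquad
\mu(E^\cap_I)\le\theta,
\qquad
(1+2\gamma)\theta\le\mu(E^\cup_I).
\]
By Lemma~\ref{lem:alternation}, each value $\theta$ is assigned to at most $2^{O(W\gamma^{-3/2})}$ phases. The phases with $\theta_0$ in one dyadic interval use $O^*(1)$ values of $\theta$. So there are at most $h=2^{O(W\gamma^{-3/2})}$ such phases, counting a possible unfinished one. This bound holds for every outcome of the random choices.

Conditioned on the past, a phase takes expected time $O^*(|F|)$ plus $O^*(1)$ per update. By Lemma~\ref{lem:trim}, the expected total time is $O^*(hm)$. With Lemma~\ref{lem:weights}, this is $m\cdot2^{\poly(1/\eps)}$. For unweighted graphs it is $m\cdot2^{O(\eps^{-3/2})}$.

\myparagraph{Sliding windows.}
Now suppose that every deletion removes the oldest edge. We divide the sequence into stages. A stage treats the edges present at its start as initial edges, and runs the algorithm above from scratch. It ends just before the first deletion of an edge that was inserted during the stage. So each stage is a one-way sequence. When it ends, all of its initial edges have been deleted, because they are older than that edge. Thus every edge takes part in at most two stages, and the sizes of all stages sum to at most $2m$. This proves our last theorem.

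\thmmix*

\myparagraph{Remarks.}
The order of the deletions is not essential. Suppose that the graph never has more than $\bar m$ edges, and that every inserted edge survives at least $\tau$ updates. Then any $\tau$ consecutive updates form a one-way sequence. Restarting after every $\tau$ updates gives amortized update time $(1+\bar m/\tau)\cdot2^{\poly(1/\eps)}$, after linear preprocessing for fixed $\eps$. The difficulty of the fully dynamic problem therefore comes from edges whose lifetime is much shorter than the size of the graph. We do not know whether Theorem~\ref{thm:dec} can be made deterministic, or whether the dependence on $1/\eps$ in Theorem~\ref{thm:mix} can be made polynomial.

\end{document}
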